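\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Nn}{{\mathcal N}}
\newcommand{\E}{\mathbb E}
\newcommand{\capt}{\operatorname{capt}}
\newcommand{\thc}{\operatorname{th}_c}

\begin{document}

\title{Capture Time and Throttling for Cops and Robbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how many cops are needed to catch a robber on a connected $n$-vertex graph if the capture must happen within $r\le n$ rounds. We show that $O(n\log r/\sqrt r)$ cops are always enough, whereas $\Omega(n/\sqrt r)$ may be needed. It follows that the largest cop throttling number of a connected graph on $n$ vertices is $n^{2/3+o(1)}$. The method also applies to directed graphs and to capture from a distance.
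\end{abstract}

\maketitle

\section{Introduction}

In a pursuit game, a team of searchers tries to catch an evader who moves through a network. Two resources are at stake: the size of the team and the time that it needs. The most studied game of this kind is Cops and Robbers, for which we refer to the book~\cite{BN}.

The game is played on a connected graph $G$ with $n$ vertices. First $k$ cops, and then one robber, choose their starting vertices. In every round each cop, and then the robber, moves to a neighbour or stays put. Everybody sees all the positions, and the cops win when one of them shares a vertex with the robber. The \emph{cop number} $c(G)$ is the least $k$ for which the cops can force a win. The \emph{capture time} $\capt_k(G)$ is the number of rounds that $k$ cops need against a perfect robber; it is infinite if $k<c(G)$. Its dependence on $k$ was studied in~\cite{BPPR}. To measure both resources at once, Breen et al.~\cite{Breen} introduced the \emph{cop throttling number}
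\[
\thc(G):=\min_k\big(k+\capt_k(G)\big).
\]

When time is ignored, Meyniel's conjecture~\cite{Frankl} predicts that $c(G)=O(\sqrt n)$. For many years the best bound was $n2^{-(1-o(1))\sqrt{\log_2 n}}$~\cite{FKL,LP,SS}. Recently, Erde~\cite{Erde} proved that
\[
c(G)=O\big(n^{3/4}\log n\big),
\]
and he reports that Geneson independently obtained essentially the same result.

Less is known when time counts. It was asked in~\cite{Breen} whether $\thc(G)=O(\sqrt n)$ always holds. Bonato et al.~\cite{Bonato} showed that it does not. Writing $\thc(n)$ for the maximum over connected graphs on $n$ vertices, their results give
\[
\Omega\big(n^{2/3}\big)\le \thc(n)\le O\left(n\sqrt{\frac{\log\log n}{\log n}}\right).
\]
These are the best bounds that we are aware of, and they leave the exponent anywhere between $2/3$ and $1$.

\bigskip

We prove that the exponent is $2/3$. More generally, for every $r\le n$ we determine, up to a factor of $\log r$, how many cops may be needed for a capture within $r$ rounds.

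Our starting point is the upper bound of Dudek, English, Frieze, MacRury and Pra\l{}at~\cite{DEFMP} for the localization number of random graphs. They let the cops play at random against a fixed strategy of the robber, and they use perfect information to turn a positive probability of success into a winning strategy. Moreover, their cops do not try to win at once. Each round only has to cut the set of possible positions of the robber by more than his next move enlarges it, and this is why the logarithm of the degree appears in their bound instead of $\log n$. We use both ideas, and the second one is the reason that we lose only $\log r$.

The step that cuts the set down rests on a lemma about one cop. She imagines a second robber who is heading for the same vertex as the real one, and she plays his moves. By symmetry, she has to guess only half of the information that the two of them reveal. The use of entropy to obtain a square root for one cop is due to Erde~\cite{Erde}. His cop walks backwards along the predicted route of a robber who does not react to her, and he then covers all possible walks. Our cop moves forwards and succeeds against a robber who does react, so we need a union bound only over the ends of a walk. The way we divide the information is close to the conservation law of Massey and Massey~\cite{MM}. We also borrow from~\cite{FKL,LP,SS} the idea of blocking vertices with large neighbourhoods at doubling times, and from~\cite{PW} the use of teams of geometrically decreasing size.

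Section~\ref{sec:results} contains the statements, and Section~\ref{sec:notation} collects the tools. In Section~\ref{sec:game} we fix the timing of the game and pass to a version with a fixed horizon. The lower bound is in Section~\ref{sec:lower} and the upper bounds are in Section~\ref{sec:upper}.

\section{Results}\label{sec:results}

Let $k_r(G)$ be the least $k$ with $\capt_k(G)\le r$, and let $k_r(n)$ be its maximum over connected graphs on $n$ vertices. Our main result combines Theorems~\ref{thm:lower} and~\ref{thm:upper}.

\begin{theorem}\label{thm:main}
There are absolute constants $a,C>0$ such that, for all integers $2\le r\le n$,
\[
a\,\frac{n}{\sqrt r}\le k_r(n)\le C\,\frac{n\log r}{\sqrt r}\,.
\]
\end{theorem}

Taking $r=\lceil (n\log n)^{2/3}\rceil$ in the upper bound, and recalling the lower bound from~\cite{Bonato}, we get the exponent of the throttling number.

\begin{corollary}\label{cor:throttling}
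Every connected graph $G$ on $n\ge2$ vertices satisfies
\[
\thc(G)=O\big((n\log n)^{2/3}\big).
\]
Consequently, $\thc(n)=n^{2/3+o(1)}$.
\end{corollary}

We may also fix the number of cops and ask for the time.

\begin{corollary}\label{cor:time}
Let $C$ be as in Theorem~\ref{thm:main}, and suppose that $C\sqrt n\log n\le k\le n/2$. Then the maximum of $\capt_k(G)$ over connected graphs on $n$ vertices is
\[
\Omega\big((n/k)^2\big)\qquad\text{and}\qquad O\big((n/k)^2\log^2(n/k)\big).
\]
\end{corollary}

For the upper bound, take $r$ to be a large constant times $(n/k)^2\log^2(n/k)$, or $r=n$ if that is smaller. For the lower bound, take $r$ to be a small constant times $(n/k)^2$. If this is less than $2$, it suffices to note that $\capt_k(G)\ge1$.

Let us compare these statements with Meyniel's conjecture. Since $c(G)\le k_r(G)$, the case $r=n$ gives $c(G)=O(\sqrt n\log n)$, which improves on~\cite{Erde}. We do not prove the conjecture itself, and we do not determine the exact order of $k_r(n)$ or of $\thc(n)$. Removing the factor $\log r$ from Theorem~\ref{thm:main} would prove the conjecture.

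\bigskip

Our lemma about one cop never reverses an edge, and it only asks her to end in the same class of vertices as the robber. This gives two further bounds. In a digraph, all players follow the directions of the arcs. We write $c^{(\rho)}(G)$ for the number of cops needed to get within distance $\rho$ of the robber.

\begin{theorem}\label{thm:variants}
Let $n\ge2$.
\begin{itemize}
\item[(i)] Every strongly connected digraph on $n$ vertices has cop number at most $16\sqrt n\log n$.
\item[(ii)] If $G$ is a connected graph on $n$ vertices and $1\le\rho<n$, then
\[
c^{(\rho)}(G)=O\big(\sqrt{n/\rho}\,\log n\big).
\]
\end{itemize}
\end{theorem}

For digraphs, Frieze, Krivelevich and Loh~\cite{FKL} proved the bound $O(n(\log\log n)^2/\log n)$. The argument of~\cite{Erde} traverses edges in both directions and does not cover this case. Part~(ii) is within a factor of $\log n$ of the order $\sqrt{n/\rho}$ conjectured by Bonato, Chiniforooshan and Pra\l{}at~\cite{BCP}.

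\section{Notation and Probabilistic Preliminaries}\label{sec:notation}

\subsection{Notation and Convention}

Logarithms are natural unless a base is shown, and all implied constants are absolute. We regard a graph as a digraph with two opposite arcs for each edge. A \emph{move} follows an arc or stays in place, and a \emph{walk} is a sequence of moves. We write $\Nn(v,i)$ for the set of vertices that can be reached from $v$ in at most $i$ moves, and $\Nn(S,i)$ for the union of these sets over $v\in S$.

\subsection{Entropy}

All random variables take finitely many values. We use the standard properties of the entropy $H$ and the mutual information $I$; see~\cite{CT}. If $Y$ and $Z$ are independent given $(X,W)$, then
\begin{equation}\label{eq:submod}
I(Y;X\mid Z,W)\le I(Y;X\mid W).
\end{equation}
Indeed, by the chain rule, the left side is at most $I(Y;X,Z\mid W)$, which equals the right side.

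Let $P$ and $Q$ be distributions such that $P$ is positive on the support $\mathcal S$ of $Q$. Then $P(\mathcal S)=\E_Q[P/Q]$, and Jensen's inequality gives
\begin{equation}\label{eq:jensen}
P(\mathcal S)\ge\exp\Big(-\E_Q\log\frac QP\Big).
\end{equation}

\subsection{Finite games}

We need two classical facts. First, in a finite game of perfect information without draws, one player has a deterministic winning strategy. The second is the minimax theorem~\cite{vN} for finite zero-sum games. It says that if a player can answer every mixed strategy of the opponent with expected payoff at least $q$, then she has one mixed strategy with expected payoff at least $q$ against all his strategies.

\subsection{Nets}

\begin{lemma}\label{lem:net}
Let $G=(V,E)$ be a connected graph on $n$ vertices, and let $0\le d\le n$ be an integer. There is a set $Z\subseteq V$ with $\Nn(Z,d)=V$ and $|Z|\le 2n/(d+1)$.
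\end{lemma}

\begin{proof}
Take a maximal set $Z$ with pairwise distances greater than $d$. Then $\Nn(Z,d)=V$. The balls of radius $\lfloor d/2\rfloor$ around the vertices of $Z$ are disjoint. By connectivity, each has at least $\lfloor d/2\rfloor+1\ge(d+1)/2$ vertices.
\end{proof}

\section{Definition and Reformulation of the Game}\label{sec:game}

\subsection{Timing of the Game}

Let $x_0$ be the starting vertex of the robber, and let $x_t$ be his position after round $t$. It is convenient to group the moves so that the robber goes first. \emph{Step} $t\ge0$ consists of his choice of $x_t$, followed by the next move of the cops. Thus a cop who stands on $x_t$ after step $t$ has caught him by round $t+1$. A robber who starts on a cop is caught immediately. Since an early capture only helps the cops, we may imagine that the play always continues.

\subsection{Reformulation with a Fixed Horizon}

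Fix a digraph $G=(V,E)$, a labelling $\kappa:V\to U$, and an integer $\ell\ge0$. Except in the proof of Theorem~\ref{thm:variants}(ii), the labelling will be the identity.

In the \emph{$\ell$-step game} with one cop, the robber starts at $x_0$ and the cop starts at $y_0$. For $t=1,\dots,\ell$, he moves to $x_t$ and then she moves to $y_t$. The \emph{history} after step $t$ is $h_t=(x_0,y_0,\dots,x_t,y_t)$.

A \emph{randomized strategy} $\tau$ of the cop consists of a distribution $\nu$ for $y_0$, which does not depend on $x_0$, and a distribution $\tau(\cdot\mid h_{t-1},x_t)$ for each of her moves. Such a strategy is a mixture of deterministic ones. Conversely, any mixture can be put in this form without changing the law of the play: give each move its conditional distribution given the history.

Given $\tau$ and a label $v$, we define the \emph{risk} $f_v$ by backward induction. Let $f_v(h_\ell)=1$ if $\kappa(x_\ell)=v\ne\kappa(y_\ell)$, and let $f_v(h_\ell)=0$ otherwise. For $1\le t\le\ell$, let
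\begin{equation}\label{eq:risk}
f_v(h_{t-1}):=\max_{x\in\Nn(x_{t-1},1)}\ \sum_y\tau(y\mid h_{t-1},x)\,f_v(h_{t-1},x,y).
\end{equation}
Thus $f_v(x_0,y_0)$ is the largest probability with which the robber can end on the label $v$ while the cop does not.

The game with several cops is defined in the same way. We say that the cops \emph{cover} $W\subseteq U$ if they can ensure that, whenever $\kappa(x_\ell)\in W$, some cop ends on a vertex with label $\kappa(x_\ell)$.

\begin{lemma}\label{lem:team}
Suppose that the robber starts at $x$, that $k\ge1$ cops start at $y^1,\dots,y^k$, and that
\[
\sum_{v\in W}\prod_{i=1}^k f_v(x,y^i)<1.
\]
Then the cops cover $W$.
\end{lemma}

\begin{proof}
Otherwise the robber has a deterministic strategy that defeats every play of the cops. Against it, let the cops follow $\tau$ independently, and let $h_t^i$ be the history of the robber and the $i$th cop.

Given the play up to step $t-1$, the vertex $x_t$ is determined and the next moves of the cops are independent. Hence, by~\eqref{eq:risk}, the product $\prod_i f_v(h_t^i)$ is a supermartingale for each $v$. Its final value is the indicator of the event that the robber ends on the label $v$ and no cop does. By the union bound over $W$, the robber wins with probability less than $1$, a contradiction.
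\end{proof}

\section{Lower Bound}\label{sec:lower}

The construction is the one used for throttling in~\cite{Bonato}: we place graphs with large cop number at the ends of long paths. The robber then uses the girth argument of Aigner and Fromme~\cite{AF}. We give the proof because we need it for all $r$.

\begin{theorem}\label{thm:lower}
If $r\ge1$ and $n>15r$, then $k_r(n)>n/(30\sqrt r)$. Moreover, $k_r(n)=\Omega(n/\sqrt r)$ for all $1\le r\le n$.
\end{theorem}

\begin{proof}
Suppose that $n>15r$. Choose a prime $p$ with $\sqrt r<p\le2\sqrt r$, and let $F$ be the incidence graph of the projective plane of order $p$. It is $(p+1)$-regular, has girth $6$, and has $2(p^2+p+1)\le14r$ vertices.

Take $N=\lfloor(n-1)/(15r)\rfloor\ge n/(30r)$ copies of $F$. Join one vertex of each copy to a common centre by a path with $r$ internal vertices. A copy together with these $r$ vertices is a \emph{branch}. Add leaves to the centre until there are $n$ vertices.

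If there are fewer than $N(p+1)$ cops, some branch starts with at most $p$ of them. The robber stays in the copy of $F$ in this branch. The other cops cannot enter that copy during the first $r$ rounds, so he ignores them.

The cops of the branch dominate at most $p(p+2)$ vertices of $F$, so he can start on an undominated vertex. The whole graph has girth $6$. Hence a cop who is not on his vertex dominates at most one of his $p+1$ neighbours in $F$, and he can always move to an undominated one. He therefore survives for $r$ rounds, and
\[
k_r(n)\ge N(p+1)>\frac{n}{30\sqrt r}\,.
\]

Finally, suppose that $r\le n\le15r$, where we may assume that $n\ge16$. Build the same graph with $\lfloor n/16\rfloor$ in place of $r$. The same strategy evades a total of $p$ cops forever, and $p=\Omega(\sqrt n)=\Omega(n/\sqrt r)$.
\end{proof}

\section{Upper Bound}\label{sec:upper}

\begin{theorem}\label{thm:upper}
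If $G$ is a connected graph on $n$ vertices and $2\le r\le n$, then
\[
k_r(G)=O\left(\frac{n\log r}{\sqrt r}\right).
\]
\end{theorem}

The difficulty is that the cops have no time to gather. Those who start near the robber may be few, and the others may be arbitrarily far away. We use two kinds of teams.

The first kind is placed before the robber's start is known. These teams do not try to catch him outright. They ensure that, if he is to survive, his position at the deadline lies in a set of fewer than $r$ vertices, and this set is known as soon as he has started. The second kind waits on a net and deals with that set. Both rely on the following lemma.

\begin{lemma}\label{lem:one}
Fix a digraph, a labelling $\kappa:V\to U$, and an integer $\ell\ge0$. Let $m\ge1$ and $0<b\le m$ be real numbers, let $A\subseteq U$ satisfy $|A|\le m$, and put $q=\sqrt b/m$. One cop has a randomized strategy in the $\ell$-step game such that, for every $x\in V$, the set
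\[
B(x):=\Big\{v\in A:\ \sum_y\nu(y)f_v(x,y)>1-q\Big\}
\]
has fewer than $b$ elements.
\end{lemma}

\begin{proof}
A deterministic strategy $\sigma$ of the robber consists of a starting vertex and a rule $x_t=\sigma(y_0,\dots,y_{t-1})$, defined for every walk of the cop. We say that it \emph{aims at} $v$ if it always ends on a vertex with label $v$.

A \emph{plan} consists of a vertex $x$, a set $B\subseteq A$ of size $\lceil b\rceil$, and, for each $v\in B$, a strategy $\sigma_v$ that starts at $x$ and aims at $v$. The \emph{payoff} of the cop against a plan is the probability that she ends on the label $v$ when she plays against $\sigma_v$, where $v$ is uniform in $B$. She is told neither $B$ nor $v$.

We claim that any strategy with payoff at least $q$ against every plan satisfies the lemma. Suppose that some $B(x)$ contains a set $B$ of size $\lceil b\rceil$. Note that $q\le1$, and that $f_v$ vanishes once the robber can no longer reach the label $v$ in time. Hence, for $v\in B$, he can reach this label from $x$, and the maximum in~\eqref{eq:risk} is always attained by a move that keeps it within reach. Let $\sigma_v$ make such moves. Then $\sigma_v$ aims at $v$, and the cop fails against it with probability $\sum_y\nu(y)f_v(x,y)>1-q$. We obtain a plan with payoff less than $q$, which proves the claim.

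If there are no plans, we are done. Otherwise, by the minimax theorem, it is enough to fix a distribution on plans and find a strategy with expected payoff at least $q$.

\medskip
\noindent\emph{Two robbers.}
Draw a plan, then draw $v$ uniformly from its set $B$, and put $\sigma=\sigma_v$. Note that $\sigma$ determines $v$. Let $\sigma'$ be a copy of $\sigma$ that is conditionally independent of it given $v$. We let the two strategies play against each other, each treating the other as the cop. That is, $x_0$ and $y_0$ are the starting vertices of $\sigma$ and $\sigma'$, and
\[
x_t=\sigma(y_0,\dots,y_{t-1}),\qquad y_t=\sigma'(x_0,\dots,x_{t-1}).
\]
Let $Q$ be the resulting distribution. All entropies below refer to $Q$.

This distribution is invariant under exchanging the two players, and it always gives $\kappa(x_\ell)=\kappa(y_\ell)=v$. Also,
\begin{equation}\label{eq:entropies}
H(v)\le\log m,\qquad H(v\mid y_0)=H(v\mid x_0)\ge H(v\mid x_0,B)\ge\log b.
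\end{equation}

We need one independence property. Fix $v$. The event that $h_{t-1}$ takes a prescribed value is the intersection of a condition on $\sigma$ and a condition on $\sigma'$: each must start at the prescribed vertex and give the prescribed answers. The same is true for $(h_{t-1},x_t)$. Therefore
\begin{equation}\label{eq:rectangle}
\text{$\sigma$ and $\sigma'$ are independent given $(v,h_{t-1})$, and given $(v,h_{t-1},x_t)$.}
\end{equation}
Moreover, given $h_{t-1}$, the vertex $x_t$ is a function of $\sigma$ and the vertex $y_t$ is a function of $\sigma'$.

\medskip
\noindent\emph{The strategy of the cop.}
She draws $y_0$ from its marginal distribution under $Q$, and she draws $y_t$ from $Q(\cdot\mid h_{t-1},x_t)$. If the condition has probability zero, she stays put. These moves are legal, because $\sigma'$ produces a walk.

Let $P$ be the distribution of $(\sigma,y_0,\dots,y_\ell)$ when she plays in this way against the random strategy $\sigma$. This tuple determines $v$ and all the $x_t$. On the support of its distribution under $Q$ we have
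\begin{align*}
P(\sigma,y_0,\dots,y_\ell)&=Q(\sigma)\,Q(y_0)\prod_{t=1}^\ell Q(y_t\mid h_{t-1},x_t),\\
Q(\sigma,y_0,\dots,y_\ell)&=Q(\sigma)\,Q(y_0\mid v)\prod_{t=1}^\ell Q(y_t\mid v,h_{t-1},x_t),
\end{align*}
where the second line uses~\eqref{eq:rectangle}. On this support the cop ends on the label $v$. By~\eqref{eq:jensen}, her expected payoff is at least $e^{-L}$, where
\[
L:=\E_Q\log\frac QP=I(y_0;v)+\sum_{t=1}^\ell I(y_t;v\mid h_{t-1},x_t).
\]

\medskip
\noindent\emph{She pays for half of the information.}
By~\eqref{eq:rectangle}, the vertices $x_t$ and $y_t$ are independent given $(v,h_{t-1})$. Using~\eqref{eq:submod} and then the symmetry of $Q$, we get
\[
I(y_t;v\mid h_{t-1},x_t)\le I(y_t;v\mid h_{t-1})=I(x_t;v\mid h_{t-1}).
\]
It follows that
\begin{align*}
2I(y_t;v\mid h_{t-1},x_t)&\le I(x_t;v\mid h_{t-1})+I(y_t;v\mid h_{t-1},x_t)\\
&=H(v\mid h_{t-1})-H(v\mid h_t).
\end{align*}
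The sum over $t$ telescopes and is at most $H(v\mid h_0)\le H(v\mid y_0)$. Hence, by~\eqref{eq:entropies},
\[
L\le H(v)-H(v\mid y_0)+\tfrac12H(v\mid y_0)\le\log m-\tfrac12\log b.
\]
Thus $e^{-L}\ge q$, as required.
\end{proof}

We next build the teams of the first kind. Given a set of candidates for $x_t$, such a team leaves only a few of them, and those that it leaves have small neighbourhoods. The second property allows us to repeat the argument at step $2t+1$.

\begin{lemma}\label{lem:prune}
Let $G=(V,E)$ be a connected graph on $n$ vertices, and let $t\ge0$, $b\ge2$ and $M\ge1$ be integers. For each $x\in V$, let $X(x)$ be a set of at most $M$ vertices. There are sets $Y(x)$ with
\[
|Y(x)|<b\qquad\text{and}\qquad|\Nn(Y(x),t+1)|\le b^{5/2},
\]
and a team of at most
\[
\frac n{\sqrt b}\Big(2\log\big(M\sqrt b\big)+3\Big)
\]
cops that catches, by step $t$, every robber with $x_t\in X(x_0)\setminus Y(x_0)$.
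\end{lemma}

\begin{proof}
If $b>n$, take $Y(x)=V$ and use no cops. Otherwise, apply Lemma~\ref{lem:one} with the identity labelling, $A=V$, $m=n$ and $\ell=t$, so that $q=\sqrt b/n$. Define
\[
Y(x):=\big\{v\in B(x):\ |\Nn(v,t+1)|<b^{3/2}\big\}.
\]
These sets satisfy both bounds. Put $k=\lceil q^{-1}\log(M\sqrt b)\rceil$. The team consists of three squads.

The first squad has $k$ cops, placed at independent vertices $y^1,\dots,y^k$ drawn from $\nu$. For $v\notin B(x)$ we have
\[
\E\prod_i f_v(x,y^i)\le(1-q)^k.
\]

The second squad also has $k$ cops. Independently, each is placed at a uniformly random vertex and receives a uniformly random number from $\{1,\dots,b\}$. For every $x$, we fix a numbering of $B(x)$ by distinct elements of $\{1,\dots,b\}$. A cop is \emph{assigned} to $v\in B(x)$ if she has the number of $v$ and stands in $\Nn(v,t+1)$. If $v\in B(x)\setminus Y(x)$, this happens with probability at least $b^{3/2}/(nb)=q$ for each cop. So no cop is assigned to $v$ with probability at most $(1-q)^k$.

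Let $u(x)$ be the number of vertices in $X(x)\cap(B(x)\setminus Y(x))$ to which no cop is assigned, and let
\[
\Phi(x):=u(x)+\sum_{v\in X(x)\setminus B(x)}\ \prod_{i=1}^k f_v(x,y^i).
\]
Then $\E\,\Phi(x)\le M(1-q)^k\le1/\sqrt b$. Call $x$ \emph{bad} if $\Phi(x)\ge1$. By Markov's inequality, the expected number of bad vertices is at most $n/\sqrt b$. Fix an outcome with at most this many, and let the third squad consist of one cop on each bad vertex. The size of the team is at most $2k+n/\sqrt b$, which is within the stated bound since $q\le1$.

A robber who starts on a bad vertex is caught at once, so suppose that $\Phi(x_0)<1$. The first squad waits during step $0$ and then covers $X(x_0)\setminus B(x_0)$, by Lemma~\ref{lem:team}. Since $u(x_0)=0$, every other vertex of $X(x_0)\setminus Y(x_0)$ has its own cop in the second squad. She has the $t+1$ moves of steps $0,\dots,t$ to get there. In both cases a cop stands on $x_t$ after step $t$.
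\end{proof}

The teams of the second kind all aim at the same step, but they set out one after another. Each one leaves less than a quarter of the permitted number of targets to the next. The set that it leaves is known when it starts to play, which gives the next team time to take up its positions.

\begin{lemma}\label{lem:finish}
Fix a digraph and a labelling $\kappa:V\to U$. Let $m\ge2$, $M\ge1$ and $s=\lceil\log_4m\rceil$. For $1\le i\le s$, let $Z_i\subseteq V$ and an integer $d_i\ge0$ satisfy $\Nn(Z_i,d_i)=V$. Let $t_0\ge0$ and $T\ge t_0+d_1+\dots+d_s$ be integers. There is a team of at most
\[
8\sqrt m\,\log(mM)\sum_{i=1}^s2^{-i}|Z_i|
\]
cops with the following property.

Suppose that at step $t_0$ the team is given sets $X\subseteq V$ and $A\subseteq U$ with $|X|\le M$ and $|A|\le m$. Then it can play so that, if $x_t\in X$ for all $t_0\le t\le T$ and $\kappa(x_T)\in A$, some cop stands on a vertex with label $\kappa(x_T)$ after step $T$.
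\end{lemma}

\begin{proof}
Put $m_i=m/4^{i-1}$, so that $m_s>1\ge m_{s+1}$, and put $t_i=t_0+d_1+\dots+d_i$. For $1\le i\le s$, the $i$th squad has
\[
k_i:=\big\lceil2\sqrt{m_i}\,\log(mM)\big\rceil\le8\cdot2^{-i}\sqrt m\,\log(mM)
\]
cops on each vertex of $Z_i$. This gives the stated total.

We define sets $A=A_1\supseteq A_2\supseteq\dots\supseteq A_{s+1}$ such that $|A_i|\le m_i$ and $A_i$ is known at step $t_{i-1}$. Given $A_i$, apply Lemma~\ref{lem:one} to it with $\ell=T-t_i$ and with $(m_i,m_{i+1})$ in place of $(m,b)$. Here $q=1/(2\sqrt{m_i})$. If $y^1,\dots,y^{k_i}$ are drawn independently from $\nu$, then
\[
\E\sum_{x\in X}\ \sum_{v\in A_i\setminus B(x)}\ \prod_{j=1}^{k_i}f_v(x,y^j)\le mM(1-q)^{k_i}<1.
\]
Fix vertices $y^1,\dots,y^{k_i}$ for which the double sum is less than $1$.

Each of these vertices can be reached from $Z_i$ in $d_i$ moves, and every vertex of $Z_i$ holds $k_i$ cops of the squad. So $k_i$ of its cops can occupy them during steps $t_{i-1}+1,\dots,t_i$. At step $t_i$ we put
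\[
A_{i+1}:=B(x_{t_i}),
\]
which has fewer than $m_{i+1}$ elements. If $x_{t_i}\in X$, then by Lemma~\ref{lem:team} these cops cover $A_i\setminus A_{i+1}$ in the remaining $T-t_i$ steps.

Finally, $|A_{s+1}|<1$. Hence every label of $A$ lies in one of the sets $A_i\setminus A_{i+1}$.
\end{proof}

We now put the two kinds of teams together.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
After decreasing $r$ by a factor of at most $2$, we may assume that $r=2^J$ with $J\ge1$. For $0\le j\le J$, put
\[
T_j:=2^j-1,\qquad b_j:=r\cdot4^{J-j},\qquad M:=r^8.
\]
Then $r\le b_j\le r^3$, and so $b_j^{5/2}\le M$. We will catch the robber by step $T_J=r-1$, that is, within $r$ rounds.

Let $X_0(x)=\{x\}$. For $j=0,\dots,J$ in turn, apply Lemma~\ref{lem:prune} to the sets $X_j(x)$ with parameters $T_j$, $b_j$ and $M$. We obtain a team and sets $Y_j(x)$, and we define
\[
X_{j+1}(x):=\Nn\big(Y_j(x),T_j+1\big).
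\]
This set has at most $b_j^{5/2}\le M$ vertices, so the construction can continue. The number of cops in these teams is at most
\[
\sum_{j=0}^J\frac{n\,2^{j-J}}{\sqrt r}\,(19\log r+3)=O\left(\frac{n\log r}{\sqrt r}\right).
\]

Suppose that none of these teams catches the robber by step $T_J$. If $x_{T_j}\in X_j(x_0)$, then Lemma~\ref{lem:prune} forces $x_{T_j}\in Y_j(x_0)$. For $j<J$ we have $T_{j+1}-T_j=T_j+1$, so he then stays in $X_{j+1}(x_0)$ from step $T_j$ to step $T_{j+1}$. By induction,
\begin{equation}\label{eq:confined}
x_t\in X_J(x_0)\ \text{ for }\ T_{J-1}\le t\le T_J,\qquad\text{and}\qquad x_{T_J}\in Y_J(x_0).
\end{equation}
Both sets are known at step $0$, and they satisfy $|X_J(x_0)|\le M$ and $|Y_J(x_0)|<r$.

We add the team of Lemma~\ref{lem:finish}, with the identity labelling, $m=r$, $t_0=T_{J-1}$, $T=T_J$, and
\[
d_i:=\left\lfloor\frac r6\Big(\frac23\Big)^{i-1}\right\rfloor.
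\]
The sum of the $d_i$ is at most $r/2=T_J-T_{J-1}$, as required. By Lemma~\ref{lem:net}, we may choose $Z_i$ with $|Z_i|\le(12n/r)(3/2)^{i-1}$. Then $\sum_i2^{-i}|Z_i|\le24n/r$, so this team has at most
\[
8\sqrt r\cdot9\log r\cdot\frac{24n}r=O\left(\frac{n\log r}{\sqrt r}\right)
\]
cops. We give it the sets $X=X_J(x_0)$ and $A=Y_J(x_0)$. By~\eqref{eq:confined}, one of its cops stands on $x_{T_J}$ after step $T_J$.
\end{proof}

Without a deadline, all the cops can wait at one vertex, and Lemma~\ref{lem:finish} alone is enough.

\begin{proof}[Proof of Theorem~\ref{thm:variants}]
In both parts we apply Lemma~\ref{lem:finish} with $X=V$, $M=n$, $A=U$, $t_0=0$ and $T=sn$. Each $Z_i$ is a single vertex, and $d_i=n$. The team has at most $8\sqrt m\log(mn)$ cops.

For part~(i), use the identity labelling and $m=n$.

For part~(ii), let $U$ be the set given by Lemma~\ref{lem:net} with $d=\lfloor\rho/2\rfloor$, and label each vertex by a nearest vertex of $U$. Two vertices with the same label are within distance $\rho$ of each other. Since $|U|\le4n/(\rho+1)$, we may take $m=4n/(\rho+1)$, and the bound follows.
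\end{proof}

\end{document}
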